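\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\sM}{\mathsf M}
\newcommand{\sH}{\mathsf H}
\newcommand{\ug}{\underline g}
\newcommand{\lam}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\p}{\partial}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}


\begin{document}

\title{Generic spectral edges and Green's function asymptotics for periodic elliptic operators. Crystals with symmetry.}
\author{Claude}
\date{Autonomous unpublished manuscript}
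\maketitle

\begin{abstract}
The asymptotics of the Green's function at a gap edge of a periodic elliptic operator is known when the edge is a non-degenerate extremum of a single band. This was recently shown to hold for generic periodic potentials. The potentials of actual crystals, however, have symmetries. They are therefore not generic, and their edges can be stably multiple. We determine the generic spectral edges in every symmetry class, including magnetic and spin--orbit ones, in all dimensions $d\ge2$. A generic edge is attained on one orbit of quasimomenta, carries an irreducible representation that obeys an explicit selection rule, and has a definite matrix-valued effective mass form. For Schr\"odinger operators with any space group, every representation allowed by the rule occurs on an open set of potentials. For $d\ge3$ we obtain the Green's function asymptotics at all these edges.
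\end{abstract}

\section{Introduction}

Consider the operator
\begin{equation}\label{E:L}
L=\sum_{j,l=1}^d D_j\,a_{jl}(x)D_l+B,\qquad
B=\sum_{j=1}^d\big(b_j(x)D_j+D_jb_j(x)\big)+c(x),
\end{equation}
on $\C^N$-valued functions in $\R^d$, where $d\ge2$ and $D_j=-i\p/\p x_j$. The scalar functions $a_{jl}$ form a real positive definite matrix, and $b_j$, $c$ are Hermitian $N\times N$ matrices. All coefficients are smooth and $\Z^d$-periodic. The main example is the Schr\"odinger operator $-\Delta+V$, written in coordinates adapted to its lattice of periods.

For a \textbf{quasimomentum} $k\in\T^*=\R^d/2\pi\Z^d$, let $H^s_k$ be the space of functions $u\in H^s_{loc}(\R^d;\C^N)$ with $u(x+\gamma)=e^{ik\cdot\gamma}u(x)$ for $\gamma\in\Z^d$. The inner product of $L^2_k=H^0_k$ is taken over a unit cell. The restriction $L(k)$ of $L$ to $H^2_k$ has discrete spectrum, and $\sigma(L)=\bigcup_k\sigma(L(k))$; see \cite{Kuch}. We write
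\[
\cE(k,\lam)=\ker(L(k)-\lam).
\]
A \textbf{spectral edge} is a boundary point of $\sigma(L)$. We state everything for edges that have a gap immediately below them. For the other edges one reverses the inequalities and the sign of $\epsilon$.

Kuchment and Raich \cite{KR} found the asymptotics of the Green's function at an edge when $d\ge3$, and the nearby energies in the gap were treated in \cite{KKR}. These results require that the edge be attained by one band function, at finitely many points, with a definite Hessian. The same hypothesis underlies the notion of effective mass. The claim that it holds generically is known as the spectral edge conjecture; see \cite{CdV} and \cite[Conjecture 5.25]{Kuch}. Klopp and Ralston \cite{KlRa} proved generic simplicity of the edges. In dimension two, Filonov and Kachkovskiy \cite{FK} showed that the extrema are always isolated, and Parnovski and Shterenberg \cite{PS} removed degeneracy by enlarging the periods. Finally, Tao and Yang \cite{TY} proved the conjecture for a residual set of bounded periodic potentials in every dimension $d\ge2$.

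This leaves out the crystals for which the notion was created. The potentials with a given non-trivial point symmetry form a nowhere dense set, so the genericity results above say nothing about them. In fact, the hypothesis itself has to be changed: the conduction band of silicon has six equivalent minima, and the top of its valence band is multiple. Solid state physics handles such edges by two working rules. The first says that eigenvalues are no more degenerate than symmetry and a count of parameters require \cite{BSW,Herring}. The second says that the dispersion relation is locally given by a matrix whose Taylor coefficients obey no constraints except symmetry \cite{LK,Lut}. Our goal is to prove these rules for generic operators of each symmetry class, and to deduce the structure of the edges and of the Green's function.

\begin{defn}\label{D:group}
A \textbf{symmetry group} is a group $\cG$ of operators
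\[
(gu)(x)=U_g\,u(\ug^{-1}x),\qquad \ug x=R_gx+t_g,
\]
where $U_g$ is a unitary or antiunitary map of $\C^N$, which contains the shifts by $\Z^d$ as a normal subgroup of finite index.
\end{defn}

We fix $\cG$ and a principal part $\sum D_ja_{jl}D_l$ that commutes with it. Let $\cX$ be the space of all operators $B$ as in \eqref{E:L} that commute with $\cG$, with the $C^\infty$ topology on the coefficients. It is a separable Fr\'echet space. The following cases are included.
\begin{itemize}
\item The \textbf{Schr\"odinger case}. Here $N=1$, the $a_{jl}$ are constant, and $\cG$ is generated by complex conjugation and by a space group $G$, acting by changes of variables. Then $\cX$ consists of the real $G$-invariant potentials.
\item The magnetic case. Here $N=1$ and $\cG$ is a magnetic space group.
\item The spin--orbit case. Here $N=2$ and $\cG$ is a double space group together with the time reversal $u\mapsto i\sigma_2\bar u$.
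\end{itemize}

An element $g$ maps $H^s_k$ onto $H^s_{gk}$, where $gk=\pm(R_g^T)^{-1}k$, with the minus sign if $U_g$ is antiunitary. The stabilizer $\cG_k$ of $k\in\T^*$ is the \textbf{little group}. We put
\[
Z_k=\{\ka\in\R^d:\ g\ka=\ka\text{ for all }g\in\cG_k\},\qquad s(k)=\dim Z_k .
\]
The quasimomenta near $k$ that have the same little group are those in $k+Z_k$.

The little group acts on $\cE=\cE(k,\lam)$. Let $\cJ_m(\cE)$ be the real vector space of homogeneous polynomials $M(\ka)$ of degree $m$ on $\R^d$, with values in Hermitian operators on $\cE$, that are \textbf{equivariant}:
\begin{equation}\label{E:equiv}
gM(\ka)g^{-1}=M(g\ka),\qquad g\in\cG_k .
\end{equation}
These spaces are computed by the representation theory of finite groups. The scalar polynomials show that
\begin{equation}\label{E:dims}
\dim\cJ_0(\cE)\ge1,\qquad \dim\cJ_1(\cE)\ge s(k).
\end{equation}
The first inequality is an equality exactly when $\cE$ is \textbf{irreducible}, i.e., has no non-trivial invariant complex subspace.

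We write $L_\ka=e^{-i\ka\cdot x}Le^{i\ka\cdot x}=L+L'(\ka)+L''(\ka)$, where $L'$ is linear and $L''$ is quadratic in $\ka$. Let $P$ be the orthogonal projector of $L^2_k$ onto $\cE$. The \textbf{velocity form} $M_1\in\cJ_1(\cE)$ and the \textbf{effective mass form} $M_2\in\cJ_2(\cE)$ are
\begin{equation}\label{E:M12}
M_1=PL'P,\qquad M_2=PL''P-PL'(L(k)-\lam)^{-1}(I-P)L'P .
\end{equation}
If $\dim\cE=1$, they are the linear and quadratic Taylor terms of the band function. We propose the following replacement for the hypothesis of \cite{KR}.

\medskip
\noindent{\bf Assumption S} (on an edge $\lam$)
{\em
\begin{description}
\item[S1] The quasimomenta $k$ with $\lam\in\sigma(L(k))$ form one $\cG$-orbit. In particular, there are finitely many of them.
\item[S2] At these points, $\cE=\cE(k,\lam)$ is irreducible.
\item[S3] All elements of $\cJ_1(\cE)$ are scalar, i.e., $\dim\cJ_1(\cE)=s(k)$.
\item[S4] $M_1=0$, and $M_2(\ka)$ is positive definite for every $\ka\ne0$.
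\end{description}}

Our main result is the spectral edge conjecture for an arbitrary symmetry.

\begin{theorem}\label{T:main}
Let $d\ge2$ and let $\cG$ be any symmetry group.
\begin{enumerate}
\item For all $B$ in a residual subset of $\cX$, every spectral edge of $L$ satisfies Assumption S.
\item An edge that satisfies Assumption S persists under small changes of $B\in\cX$. It keeps its little group and its multiplicity, and it still satisfies Assumption S.
\end{enumerate}
\end{theorem}

Conditions S2 and S3 involve only the representation, so they form a selection rule for stable edges. In the Schr\"odinger case there are no further restrictions.

\begin{theorem}\label{T:converse}
In the Schr\"odinger case, let $k\in\T^*$. Let $\cE\neq0$ be a finite-dimensional Hilbert space on which $\cG_k$ acts, each $g$ unitarily or antiunitarily according to the type of $U_g$, and the shifts by the same scalars as on $L^2_k$. Suppose that $\cE$ satisfies S2 and S3.

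Then there is a non-empty open set of $G$-invariant potentials having an edge that satisfies Assumption S and is of type $\cE$. This means that it is attained at a point of $k+Z_k$, as close to $k$ as we wish, where the eigenspace is isomorphic to $\cE$ up to unimodular factors in the action.
\end{theorem}

For instance, let $G$ be the full symmetry group of the cubic lattice and let $k=0$. The inversion acts on an irreducible $\cE$ as $\pm I$, so $\cJ_1(\cE)=0$. Hence double and triple edges occur on open sets of cubic potentials, and the simplicity assertions of \cite{KlRa,TY} fail in this class.

Next we describe the Green's function. Let the edge be $\lam=0$, and let $k_1,\dots,k_n$ be the orbit in S1. Let the columns of the matrix $\Psi_j(x)$ be an orthonormal basis of $\cE(k_j,0)$, and let $H_j(\ka)$ be the matrix of $M_2$ in this basis. If $d\ge3$, the distribution
\[
\Gamma_j(x)=(2\pi)^{-d}\int_{\R^d}e^{i\ka\cdot x}H_j(\ka)^{-1}\,d\ka
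\]
is a fundamental solution of the constant coefficient elliptic system $H_j(D)$. It is homogeneous of degree $2-d$ and smooth for $x\neq0$.

\begin{theorem}\label{T:green}
Let $d\ge3$ and let the edge $\lam=0$ satisfy Assumption S. Then $(L+\epsilon)^{-1}$ converges weakly as $\epsilon\downarrow0$, as an operator from $L^2_{comp}$ to $L^2_{loc}$. The kernel of the limit satisfies
\begin{equation}\label{E:green}
G(x,y)=\sum_{j=1}^n\Psi_j(x)\,\Gamma_j(x-y)\,\Psi_j(y)^*+O\big(|x-y|^{1-d}\big),\qquad |x-y|\to\infty .
\end{equation}
Thus, after a spectral shift, \eqref{E:green} holds at every edge of a generic operator with any prescribed symmetry.
\end{theorem}

For $n=1$ and a simple edge, \eqref{E:green} is the formula of \cite{KR}. The first part of Theorem \ref{T:main} follows from a statement about the whole dispersion relation.

\begin{theorem}\label{T:bands}
For all $B$ in a residual subset of $\cX$, the following holds at every point $(k,\lam)$ with $\cE=\cE(k,\lam)\ne0$.
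\begin{enumerate}
\item The nearby points $(k',\lam')$ with the same little group and multiplicity form a manifold of dimension $s(k)+1-\dim\cJ_0(\cE)$. In particular, this number is non-negative, and $\cE$ is irreducible if $s(k)=0$.
\item Suppose that $M_1=0$. Then S2 and S3 hold, and the function $(\ka,v)\mapsto\langle M_2(\ka)v,v\rangle$ has no critical point with $\ka\ne0$, $v\ne0$. Moreover, $M_1\neq0$ at all points $(k',\lam)$ of the dispersion relation with $k'\notin\cG k$.
\end{enumerate}
\end{theorem}

The first statement is the counting rule of \cite{BSW,Herring}. The rule about Taylor coefficients is proved to all orders in Theorem \ref{T:transv}.

The difficulty created by symmetry is the following. The first variation of an eigenvalue under invariant potentials sees only products of Bloch functions at the same point, summed over the group. Such sums may cancel, and the arguments of \cite{TY}, which work with a single Bloch function, are not available. The same obstacle arises on compact manifolds, where Zelditch \cite{Zel} obtained generic irreducibility of Laplace eigenspaces under a restriction on the dimensions of the representations.

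We use the second variation instead. Up to a smooth term, its kernel is the product of a local Green's function and a symmetrized two-point function $F(x,y)$. The leading Taylor term of $F$ at the diagonal is a harmonic polynomial, and such a polynomial cannot cancel the pole of the Green's function. Hence the second variation has infinite rank, and the cancellations occur only in infinite codimension.

The transversality scheme goes back to Uhlenbeck \cite{Uhl} and Colin de Verdi\`ere \cite{CdV}. The strategy of confining relations between products of solutions to infinite codimension was used by Wendl \cite{Wendl} for Cauchy--Riemann operators with symmetry; see also \cite{DW}, and \cite{GK} for the Laplacian without symmetry.

Section \ref{S:reduction} reduces the problem to finite matrices, and Section \ref{S:second} studies their second variation. Theorems \ref{T:main} and \ref{T:bands} are proved in Section \ref{S:generic}, Theorem \ref{T:converse} in Section \ref{S:converse}, and Theorem \ref{T:green} in Section \ref{S:green}. Some remarks are collected in Section \ref{S:remarks}.

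\section{A finite-dimensional reduction of the problem}\label{S:reduction}

We will often use Aronszajn's \textbf{unique continuation} theorem \cite{Aron}. It states that a solution of $(L-\lam)u=0$ in a connected open set which vanishes to infinite order at one point is identically zero. It applies to \eqref{E:L} because the principal part is scalar and real.

\subsection{Expansion near a quasimomentum}

The operator $L_\ka$ on $H^2_k$ is unitarily equivalent to $L(k+\ka)$. Since $ge^{i\ka\cdot x}g^{-1}$ is a unimodular constant times $e^{i(g\ka)\cdot x}$, we have
\begin{equation}\label{E:Lequiv}
gL_\ka g^{-1}=L_{g\ka}.
\end{equation}
In the next lemma, subscripts denote homogeneous Taylor terms at $\ka=0$.

\begin{lemma}\label{L:expand}
Let $\Phi(\ka):\C^r\to H^2_k$, $\iota(\ka):\C^r\to L^2_k$ and the $r\times r$ matrix $\sM(\ka)$ be analytic near $0$ and satisfy
\[
(L_\ka-\lam)\Phi(\ka)=\iota(\ka)\sM(\ka).
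\]
Assume that $\Phi_0$ is an isomorphism onto $\cE(k,\lam)$ and that $\Phi_0^*\iota_0=I$. Then $\sM_0=0$ and $\sM_1=\Phi_0^*M_1\Phi_0$. If $M_1=0$, then $\sM_2=\Phi_0^*M_2\Phi_0$.
\end{lemma}

\begin{proof}
We compare terms of equal degree and apply $\Phi_0^*$, which annihilates the range of $L(k)-\lam$. Degree zero gives $\sM_0=0$. Degree one reads $(L-\lam)\Phi_1+L'\Phi_0=\iota_0\sM_1$, which gives $\sM_1$. If $M_1=0$, it also gives $(I-P)\Phi_1=-(L(k)-\lam)^{-1}L'\Phi_0$. Degree two then gives $\sM_2=\Phi_0^*(L'\Phi_1+L''\Phi_0)$. The part $P\Phi_1$ does not contribute, since $PL'P=0$.
\end{proof}

Take for $\Phi=\iota$ an analytic orthonormal frame of the spectral subspace of $L_\ka$ that belongs to the eigenvalues near $\lam$. We denote the resulting Hermitian matrix by $\sH(\ka)$. If $\lam$ is an edge, then $\sH(\ka)\ge0$ for small $\ka$. Therefore
\begin{equation}\label{E:edge}
M_1=0\quad\text{and}\quad M_2(\ka)\ge0\qquad\text{at every spectral edge.}
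\end{equation}

\subsection{A Grushin problem with a localized border}

We need a different frame, whose columns solve $(L-\lam)u=0$ on a large open set for all $\ka$. The maps $\ug$ form a crystallographic group. Choose a small closed ball whose images under the distinct maps $\ug$ are disjoint. Let $\chi\ge0$, $\chi\not\equiv0$, be a smooth invariant function supported in the union of these images, and let $\Omega$ be the complement of this union. The set $\Omega$ is open and invariant. It is connected because $d\ge2$.

Fix $B^0\in\cX$ and an eigenspace $\cE=\cE(k,\lam^0)\ne0$ of the corresponding operator. Define $\iota:\cE\to L^2_k$ by $\iota v=\chi v$, and consider the Grushin problem (see \cite{SZ})
\begin{equation}\label{E:grushin}
\begin{pmatrix}L_\ka-\lam&\iota\\ \iota^*&0\end{pmatrix}^{-1}
=\begin{pmatrix}S&\Phi\\ \Phi^*&-\sM\end{pmatrix}.
\end{equation}
The inverse exists at $(\ka,\lam,B)=(0,\lam^0,B^0)$. Indeed, the operator is self-adjoint and Fredholm. If $(u,v)$ is in its kernel, pairing the first equation with $v$ gives $\langle\chi v,v\rangle=0$, and so $v=0$ by unique continuation. Then $u\in\cE$ and $\langle\chi u,u\rangle=0$, so $u=0$.

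Thus $S$, $\Phi$ and $\sM$ are analytic in $(\ka,\lam,B)$ near this point, where $B$ is measured by the $C^1$ norm of its coefficients. For real parameters $S$ and $\sM$ are self-adjoint, and
\begin{equation}\label{E:identities}
(L_\ka-\lam)\Phi=\iota\sM,\qquad \iota^*\Phi=I,\qquad (L_\ka-\lam)S=I-\iota\Phi^* .
\end{equation}
Put $\Psi(\ka)=e^{i\ka\cdot x}\Phi$ and $\widetilde S(\ka)=e^{i\ka\cdot x}Se^{-i\ka\cdot x}$. We record four properties.
\begin{enumerate}
\item[(a)] $\Psi(\ka)$ maps $\ker\sM$ bijectively onto $\cE(k+\ka,\lam)$.
\item[(b)] In $\Omega$ we have $(L-\lam)\Psi(\ka)=0$ and $(L-\lam)\widetilde S(\ka)f=f$.
\item[(c)] $\sM$ satisfies \eqref{E:equiv}. For $g\in\cG_k$, the map $g\Psi(\ka)g^{-1}$ is a unimodular multiple of $\Psi(g\ka)$.
\item[(d)] $\p_\lam\sM=-\Psi^*\Psi<0$, and for small $B'\in\cX$
\begin{equation}\label{E:variation}
\sM(B+B')=\sM(B)+\Psi^*B'\Psi-\Psi^*B'\widetilde SB'\Psi+O(\|B'\|^3).
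\end{equation}
\end{enumerate}
Properties (a) and (b) follow from \eqref{E:grushin} and \eqref{E:identities}, (c) from \eqref{E:Lequiv}, and (d) from the Neumann series for \eqref{E:grushin}.

\subsection{Charts and jets}\label{SS:charts}

Let $k_1,\dots,k_n$ lie in different orbits, and let $\cE_i=\cE(k_i,\lam^0)\ne0$ for $B=B^0$. We apply the above construction at each $k_i$ and obtain $\sM_i$, $\Psi_i$, $\widetilde S_i$. A \textbf{chart} with this center consists of a neighborhood $\cU\subset\cX$ of $B^0$ and a neighborhood
\[
\Theta\subset\R\times Z_{k_1}\times\dots\times Z_{k_n}
\]
of $(\lam^0,0,\dots,0)$. We take them so small that, for $B\in\cU$ and $\theta=(\lam,\ka_1,\dots,\ka_n)\in\Theta$:
\begin{enumerate}
\item[(i)] $g(k_i+\ka_i)=k_{i'}+\ka_{i'}$ in $\T^*$ only if $i=i'$ and $g\in\cG_{k_i}$;
\item[(ii)] $\Psi_i(\ka_i)v$ vanishes on $\Omega$ only if $v=0$.
\end{enumerate}
Condition (ii) holds at the center by unique continuation, and it is an open condition.

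Fix $m\ge0$. Let $J(B,\theta)$ be the collection of the Taylor polynomials of degree $m$ of the functions $\xi\mapsto\sM_i(\ka_i+\xi,\lam,B)$, $\xi\in\R^d$. By (c), this defines a map
\begin{equation}\label{E:jet}
J:\cU\times\Theta\to\cJ=\bigoplus_{i=1}^n\bigoplus_{l=0}^m\cJ_l(\cE_i).
\end{equation}

\section{The second variation}\label{S:second}

The following theorem is the key step. It needs no genericity assumption.

\begin{thm}\label{T:rank}
For every $(B,\theta)\in\cU\times\Theta$ and every non-zero linear functional $\Lambda$ on $\cJ$, the bilinear form $\Lambda\circ d_B^2J(B,\theta)$ on $\cX$ has infinite rank.
\end{thm}

The proof occupies the rest of this section, in which $B$, $\theta$ and $\Lambda$ are fixed.

\subsection{The two-point function}

We extend the $i$th component of $\Lambda$ to all Hermitian polynomials of degree at most $m$ by composing it with the averaging over $\cG_{k_i}/\Z^d$. This gives an invariant functional
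\[
\Lambda_i(M)=\sum_{|\alpha|\le m}\tr\big(\Lambda_{i,\alpha}\,\p_\ka^\alpha M(\ka_i)\big)
\]
with Hermitian $\Lambda_{i,\alpha}$. Regard $\Psi_i(\ka,x)$ as a linear map $\cE_i\to\C^N$ and set
\[
F_i(x,y)=\sum_{|\alpha|\le m}\p_\ka^\alpha\big[\Psi_i(\ka,x)\Lambda_{i,\alpha}\Psi_i(\ka,y)^*\big]_{\ka=\ka_i}.
\]
This is a smooth Hermitian kernel of finite rank. We use the same letter for the operator that it defines on compactly supported functions.

For such a function $f$, the number $\langle F_if,f\rangle$ is the value of $\Lambda_i$ on the family of Hermitian forms
\[
v\mapsto|\langle\Psi_i(\ka)v,f\rangle_{L^2(\R^d)}|^2.
\]
By (c) and the invariance of $\Lambda_i$, it does not change when $f$ is replaced by $gf$ with $g\in\cG_{k_i}$. So $F_i$ commutes with $\cG_{k_i}$. Hence
\[
F=\frac1{|\cG/\Z^d|}\sum_{i=1}^n\ \sum_{g\in\cG/\Z^d}gF_ig^{-1}
\]
is well defined and commutes with $\cG$. We have $F(y,x)=F(x,y)^*$. By (b), $(L-\lam)F(\cdot,y)=0$ in $\Omega$.

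\begin{lemma}\label{L:nonzero}
If $O\subset\Omega$ is an open ball, then $F$ does not vanish identically on $O\times O$.
\end{lemma}

\begin{proof}
Suppose that it does. Unique continuation in each variable gives $F=0$ on $\Omega\times\Omega$. Fix $x,y\in\Omega$. As a function of $\gamma\in\Z^d$, the kernel of $gF_ig^{-1}$ at $(x+\gamma,y)$ is a polynomial times $e^{i\gamma\cdot g(k_i+\ka_i)}$. Exponential polynomials with different characters are linearly independent. By (i), the terms of $F$ with the character $k_i+\ka_i$ add up to a positive multiple of $F_i$. Thus $F_i(x+\gamma,y)=0$ for all $i$ and $\gamma$.

Choose $i$ with $\Lambda_i\neq0$, and let $l$ be the largest $|\alpha|$ for which $\Lambda_{i,\alpha}\ne0$. The terms of degree $l$ in $\gamma$ give
\[
\Psi_i(\ka_i,x)\Big(\sum_{|\alpha|=l}\gamma^\alpha\Lambda_{i,\alpha}\Big)\Psi_i(\ka_i,y)^*=0,\qquad x,y\in\Omega .
\]
By (ii), all $\Lambda_{i,\alpha}$ with $|\alpha|=l$ vanish. This is a contradiction.
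\end{proof}

\subsection{Isolating the singular part}

Let $\cG^0$ be the subgroup of those $g$ for which $\ug$ is the identity. Let $\mathfrak A$ be the set of complex $N\times N$ matrices that commute with all $U_g$, $g\in\cG^0$. It is a real vector space closed under taking adjoints, and $F(x,y)\in\mathfrak A$.

Choose a ball $O\subset\Omega$ whose images $\ug O$ have disjoint closures. We take it so small that the Dirichlet problem for $L-\lam$ in $O$ is invertible. Let $T$ be its inverse and $T(x,y)$ the kernel of $T$.

Let $w,w'\in C_0^\infty(O)$ be real. Let $\beta'$ be the multiplication by $w'$, and let $\beta$ be one of the operators
\begin{equation}\label{E:beta}
Cw\quad(C=C^*\in\mathfrak A),\qquad\qquad C(w\p_j+\p_jw)\quad(C=-C^*\in\mathfrak A).
\end{equation}
Here $\p_jw$ denotes the composition of operators. Both $\beta$ and $\beta'$ are symmetric and commute with $\cG^0$. Hence $B_\beta=\sum_{g\in\cG/\cG^0}g\beta g^{-1}$ and the similarly defined $B_{\beta'}$ belong to $\cX$.

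\begin{lemma}\label{L:singular}
Fix $C$ and $j$ in \eqref{E:beta}. There are a constant $c_0>0$ and a function $r\in C^\infty(O\times O)$ such that, for all $w$ and $w'$,
\[
\Lambda\,d^2_BJ[B_\beta,B_{\beta'}]=-c_0\re\tr(\beta T\beta'F)+\iint r(x,y)w(x)w'(y)\,dx\,dy .
\]
\end{lemma}

\begin{proof}
By \eqref{E:variation}, the left side equals
\[
-\sum_i\Lambda_i\big(\Psi_i^*(B_\beta\widetilde S_iB_{\beta'}+B_{\beta'}\widetilde S_iB_\beta)\Psi_i\big).
\]
Only the restriction of $\widetilde S_i(\ka)$ to the union of the sets $\ug O$ enters here. We compare it with the operator that acts as $gTg^{-1}$ on each $\ug O$.

The difference is self-adjoint, and by (b) it is annihilated by $L-\lam$. Its kernel therefore solves a homogeneous elliptic system in the pair $(x,y)$. This system does not depend on $\ka$, so the $\ka$-derivatives of the kernel solve it as well. All these kernels are smooth, and after an integration by parts they produce the term with $r$.

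The other operator does not depend on $\ka$. Its contribution is
\[
-2\sum_i\ \sum_{g\in\cG/\Z^d\cG^0}\re\tr\big(g\beta T\beta'g^{-1}F_i\big).
\]
The real part of a trace is invariant under unitary and antiunitary conjugation. So each term equals $\re\tr(\beta T\beta'g^{-1}F_ig)$. It depends only on the coset of $g$, and averaging over $\cG/\Z^d$ gives the claim.
\end{proof}

For the two choices in \eqref{E:beta}, the expression $\re\tr(\beta T\beta'F)$ is the integral of $w(x)w'(y)$ against
\begin{align*}
K_0(x,y)&=\re\tr\big(C\,T(x,y)F(y,x)\big),\\
K_j(x,y)&=\re\tr\big(C\,[\p_{x_j}T(x,y)\,F(y,x)-T(x,y)\,\p_{x_j}F(y,x)]\big),
\end{align*}
respectively.

\subsection{The pole is not cancelled}

Suppose that $\Lambda\circ d_B^2J$ has finite rank. Then each of the kernels $r-c_0K_0$ and $r-c_0K_j$ defines a bilinear form of finite rank in $(w,w')$. If one argument is fixed, this form is given by integration against a smooth function, because $F$ has finite rank and $T$ maps $C_0^\infty(O)$ into $C^\infty(O)$. A form of finite rank is a finite sum of products of such functionals. Consequently, for every admissible $C$,
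\begin{equation}\label{E:smooth}
\text{the kernels $K_0$, $K_j$ extend smoothly across the diagonal.}
\end{equation}

By Lemma \ref{L:nonzero}, we can fix $y\in O$ such that $F(\cdot,y)\not\equiv0$ in $O$. Put $z=x-y$, and use linear coordinates in which $a_{jl}(y)=\delta_{jl}$. By unique continuation,
\[
F(y,x)=p(z)+O(|z|^{\nu+1}),
\]
where $p\ne0$ is a homogeneous polynomial of some degree $\nu\ge0$ with values in $\mathfrak A$. The lowest order terms of the equation $(L-\lam)F(\cdot,y)=0$ show that $\Delta p=0$.

There is $C\in\mathfrak A$ for which the harmonic polynomial $p_C=\re\tr(Cp)$ is not zero. For example, one can take the adjoint of a non-zero value of $p$. Passing to the Hermitian or the skew-Hermitian part, we may assume that $C=\pm C^*$.

The usual parametrix construction gives, as $z\to0$,
\[
T(x,y)=\Gamma_0(z)\big(I+o(1)\big),\qquad \nabla_xT(x,y)=\nabla\Gamma_0(z)I+o(|z|^{1-d}).
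\]
Here $\Gamma_0$ is a non-zero multiple of $|z|^{2-d}$ if $d\ge3$, and of $\log|z|$ if $d=2$. If $C=C^*$, then
\[
K_0=\Gamma_0(z)\big(p_C(z)+o(|z|^\nu)\big).
\]
If $C=-C^*$ and $\nu=0$, then the $K_j$ are unbounded, contrary to \eqref{E:smooth}. If $C=-C^*$ and $\nu\ge1$, then Euler's identity gives
\[
\sum_jz_jK_j=-(\nu+d-2)\,\Gamma_0(z)\big(p_C(z)+o(|z|^\nu)\big).
\]
In both remaining cases, \eqref{E:smooth} yields a smooth function $h$ with $h(z)=\Gamma_0(z)(p_C(z)+o(|z|^\nu))$.

If $d=2$, then $h$ behaves like a non-zero multiple of $t^\nu\log t$ along some ray. This contradicts Taylor's formula.

If $d\ge3$, then $t^{d-2-\nu}h(tz)\to\Gamma_0(z)p_C(z)$ as $t\downarrow0$. Since $h$ is smooth and the limit is not zero, the limit is a polynomial of degree $\nu+2-d<\nu$. So on the unit sphere $p_C$ agrees with a polynomial of lower degree. A spherical harmonic of degree $\nu$ is orthogonal to all such polynomials, and hence $p_C=0$. This contradiction proves Theorem \ref{T:rank}. \qed

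\section{Generic structure of the dispersion relation}\label{S:generic}

\subsection{Transversality}

We use the following standard consequence of Sard's theorem.

\begin{lemma}\label{L:sard}
Let $Y$ be a finite-dimensional manifold. Let $f$ be a smooth map from an open subset of $\cX\times Y$ to $\R^q$ such that $d_Bf$ is onto at every point. Let $\Sigma\subset\R^q$ be a submanifold. Then $f(B,\cdot)$ is transversal to $\Sigma$ for all $B$ outside a meagre set.
\end{lemma}

\begin{proof}
Cover the domain by countably many products $\cU'\times Y'$, with $\cU'$ open and $Y'$ compact, on each of which $d_Bf$ is already onto on a fixed finite-dimensional subspace $\mathcal W\subset\cX$. Exhaust $\Sigma$ by countably many compact sets $\Sigma'$. Consider those $B\in\cU'$ for which transversality fails at a point of $Y'$ that is mapped into $\Sigma'$. They form a closed subset of $\cU'$. By the finite-dimensional parametric transversality theorem, this set meets every translate of $\mathcal W$ in a null set. Hence it is nowhere dense.
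\end{proof}

\begin{thm}\label{T:transv}
Fix a chart, an order $m$, and a submanifold $\Sigma\subset\cJ$. For all $B\in\cU$ outside a meagre set, the differential $d_BJ(B,\theta)$ is onto for every $\theta\in\Theta$, and the map $J(B,\cdot)$ is transversal to $\Sigma$. In particular, this map avoids $\Sigma$ if
\[
\operatorname{codim}\Sigma>1+s(k_1)+\dots+s(k_n).
\]
\end{thm}

\begin{proof}
Let $Y$ be the product of $\Theta$ and the unit sphere of $\cJ^*$, and let $q>\dim Y$. By Theorem \ref{T:rank}, for each point of $\cU\times Y$ there are $B_1,\dots,B_q\in\cX$ such that the map
\[
f(B,\theta,\Lambda)=\big(\Lambda\,d_BJ(B,\theta)[B_l]\big)_{l=1}^q
\]
has a surjective $B$-differential near this point. Transversality of $f(B,\cdot)$ to $\{0\}$ means that it has no zeros. Apply Lemma \ref{L:sard} in countably many such neighborhoods covering $\cU\times Y$. We find that, for $B$ outside a meagre set, $\Lambda\circ d_BJ(B,\theta)\ne0$ for all $(\theta,\Lambda)\in Y$. This is the first claim.

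The second claim follows from Lemma \ref{L:sard}, applied to $J$ on the open set where $d_BJ$ is onto.
\end{proof}

\subsection{Proof of Theorem \ref{T:bands}}

Fix a little group and a multiplicity. There are countably many choices. The triples $(B,k,\lam)$ with these data form a separable metrizable space. It is covered by countably many charts with $n=1$ whose centers belong to it. So it suffices to work in one such chart. Let its center be $(B^0,k_1,\lam^0)$, and take $m=2$.

Consider a triple with the given data and $k=k_1+\ka_1$. By (a), $\sM(\ka_1,\lam,B)=0$. By (a) and (c), $\Psi(\ka_1)$ is an isomorphism of $\cE_1$ onto $\cE=\cE(k,\lam)$ that intertwines the actions up to unimodular factors. Hence $M\mapsto\Psi^*M\Psi$ identifies $\cJ_l(\cE)$ with $\cJ_l(\cE_1)$. By Lemma \ref{L:expand}, it takes $M_1$ to the linear part of $J(B,\theta)$. If $M_1=0$, it also takes $M_2$ to the quadratic part.

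Statement 1 now expresses transversality to the subspace of jets with zero constant term.

The jets with zero constant and linear terms form a subspace of codimension $\dim\cJ_0+\dim\cJ_1$. For generic $B$ it can be met only if this number is at most $1+s(k)$. In view of \eqref{E:dims}, this gives S2 and S3.

Let $\Delta\subset\cJ_2(\cE_1)$ consist of those $H$ for which $\langle H(\ka)v,v\rangle$ has a critical point with $\ka\ne0$, $v\ne0$. This set is semialgebraic. Let $|\ka|$ be a $\cG$-invariant Euclidean norm, so that $|\ka|^2I\in\cJ_2$. If $H+t|\ka|^2I\in\Delta$, then $-t$ is a critical value of $\langle H(\ka)v,v\rangle$ on the product of the unit spheres. By Sard's theorem, $\Delta$ has empty interior. Thus it is a finite union of submanifolds of positive codimension. The set $\{0\}\times\{0\}\times\Delta$ has codimension greater than $1+s(k)$, and it is generically avoided.

Finally, cover the quadruples $(B,k,k',\lam)$ with $k'\notin\cG k$ in the same way by charts with $n=2$. The constant and linear terms vanish at both points on a subspace of codimension at least $2+s(k)+s(k')$. This exceeds $\dim\Theta$, so the subspace is generically avoided. \qed

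\subsection{Proof of Theorem \ref{T:main}}

Let $B$ be as in Theorem \ref{T:bands} and let $\lam$ be an edge. By \eqref{E:edge}, $M_1=0$ wherever $\lam$ is attained. So Theorem \ref{T:bands} gives S1, S2 and S3. The function $\langle M_2(\ka)v,v\rangle$ is non-negative, and each of its zeros is a critical point. This gives S4 and proves statement 1.

For statement 2 we need a lemma, which will be used again in Section \ref{S:converse}.

\begin{lemma}\label{L:stable}
Let $\cE$ satisfy S2 and S3. Let $\sM^0(\ka,\lam)$ be a smooth equivariant family of Hermitian operators on $\cE$ with $\p_\lam\sM^0<0$. Assume that $\sM^0(\ka,0)=H(\ka)+O(|\ka|^3)$, where $H\in\cJ_2(\cE)$ is positive definite for $\ka\ne0$.

Then there are a neighborhood of $(0,0)$ and a constant $c>0$ with the following property. For every equivariant Hermitian family $\sM$ that is sufficiently $C^3$-close to $\sM^0$, there is a point $(\ka',\lam')\in Z_k\times\R$ near $(0,0)$ such that $\sM(\ka',\lam')=0$ and, in this neighborhood,
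\begin{equation}\label{E:stable}
\sM(\ka,\lam)>0\qquad\text{whenever}\qquad\lam<\lam'+c|\ka-\ka'|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\ka\in Z_k$. By S2, $\sM(\ka,\lam)=\mu(\ka,\lam)I$. By S3, the full $\ka$-differential of $\sM$ at this point is $\ell I$, where $\ell$ is an invariant linear form. Such a form is zero if it vanishes on $Z_k$.

Consider the system $\mu=0$, $d_\ka\mu=0$ on $Z_k\times\R$. For $\sM^0$ the origin is a non-degenerate solution, since there $\p_\lam\mu<0$, $d_\ka\mu=0$ and $d^2_\ka\mu>0$. So for $\sM$ there is a nearby solution $(\ka',\lam')$. At this point $\sM$ and its full $\ka$-differential vanish. Taylor's formula gives $\sM(\ka,\lam')\ge c_1|\ka-\ka'|^2$ in a fixed neighborhood. Together with $-C\le\p_\lam\sM<0$, this implies \eqref{E:stable}.
\end{proof}

Let the edge $\lam^0=0$ of the operator with $B=B^0$ satisfy Assumption S. Apply the lemma to the matrix $\sM$ from \eqref{E:grushin}, with $B$ close to $B^0$. Outside a neighborhood of the orbit of $k$, the perturbed operator has no eigenvalues near $0$. Near $k$, property (a) and \eqref{E:stable} show that the small eigenvalues are at least $\lam'+c|\ka-\ka'|^2$, and that all of them equal $\lam'$ at $\ka=\ka'$. Hence $\lam'$ is an edge that satisfies S1--S3. Lemma \ref{L:expand}, applied to $\sH$, gives S4. \qed

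\section{Edges of a prescribed type}\label{S:converse}

In this section we prove Theorem \ref{T:converse}. We use Euclidean coordinates, in which $L=-\Delta+V$ and $G$ acts by isometries. We first realize the edge on a periodic graph, and then approximate the graph by a potential. Such approximations of graphs go back to Colin de Verdi\`ere \cite{CdV2}.

\subsection{A discrete model}

Induce $\cE$ from $\cG_k$ to $\cG$. Complex conjugation acts on the induced space as an antiunitary involution that commutes with $G$. Its fixed vectors carry an orthogonal representation $\pi$ of $G$ in some $\R^q$. Under the shifts, the complexification of $\pi$ splits according to the points of the orbit $\cG k$, and the summand at $k$ is $\cE$.

To a system of linear equations we associate its bipartite graph. The vertices are the unknowns and the equations, and the edges are the non-zero coefficients.

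\begin{lemma}\label{L:graph}
There is a locally finite $G$-invariant homogeneous linear system $Au=0$ with non-negative coefficients such that:
\begin{enumerate}
\item its graph is embedded in $\R^d$ in a $G$-invariant way, with straight edges on which $G$ acts freely;
\item all its solutions are bounded, and the real ones form the representation $\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi$ be the Dirichlet cell of a point with trivial stabilizer. Each facet of $\Pi$ has the form $f=\Pi\cap g_f\Pi$, and the elements $g_f$ generate $G$. Place $q$ unknowns inside $\Pi$, and let $\mathbf u_g\in\R^q$ be the vector of their images in $g\Pi$. We will impose the relations
\begin{equation}\label{E:relations}
\mathbf u_g=\pi(g_f)\,\mathbf u_{gg_f}.
\end{equation}
Their solutions are $\mathbf u_g=\pi(g)^{-1}v$, $v\in\R^q$. Everything below is done in $\Pi$ and then repeated by $G$. All new unknowns will be determined by the old ones.

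Suppose that $g_f$ is not the reflection in $f$. Choose generic points $z_1,\dots,z_q\in f$, and place unknowns at $z_l$ and at $g_f^{-1}z_l\in\p\Pi$. Inside $\Pi$, place the equations
\[
u(z_l)=(\mathbf u_1)_l,\qquad u(g_f^{-1}z_l)=(\pi(g_f)\mathbf u_1)_l .
\]
Together with their images they express \eqref{E:relations}.

If $g_f$ is the reflection in $f$, choose a basis of linear forms $\ell$ on $\R^q$ with $\ell\circ\pi(g_f)=\pm\ell$. For the plus sign, place an unknown at a new generic point $z\in f$, and the equation $u(z)=\ell(\mathbf u_1)$ inside $\Pi$. For the minus sign, place the equation $\ell(\mathbf u_1)+\ell(\mathbf u_{g_f})=0$ at a new generic point of $f$.

Draw the edges as polygonal arcs in general position inside $\Pi$. Along any edge we may insert a new equation $u+u'=0$ and a new unknown $u'$. Repeated insertions change the sign of a coefficient or carry a copy of an unknown along the edge.

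Crossings occur only if $d=2$. At a crossing, bring copies $u$, $v$ of the two unknowns up to it. Erase the two short crossing pieces, and continue the edges on the other side from new unknowns $u_1$, $v_1$. The cyclic order of these four vertices is $u,v,u_1,v_1$. Put an unknown $w$ at the center, and put the equations
\[
u+v+w=0,\qquad v+u_1+w=0,\qquad u_1+v_1+w=0
\]
in three of the quadrants. This piece is planar, and it forces $u_1=u$ and $v_1=v$. Further insertions make all coefficients positive and all edges straight.
\end{proof}

On functions on the vertices, with the unknowns listed first, consider
\[
h=\begin{pmatrix}0&-A^T\\-A&-I\end{pmatrix}.
\]
For $\lam>-1$, eliminating the second component from $h-\lam$ leaves the operator $(1+\lam)^{-1}A^TA-\lam$. Hence $(-1,0)$ is a gap of $h$. The value $0$ is attained exactly on the orbit of $k$, and the eigenspace at $k$ is $\cE$.

The small eigenvalues at $k+\ka$ are bounded below by $c|\ka|^2$. To see this, write $A(\ka)=A_0+A_1(\ka)+O(|\ka|^2)$ for the operator $e^{-i\ka\cdot z}Ae^{i\ka\cdot z}$ on sequences with quasimomentum $k$. If the bound fails, there are unit vectors $u$ with $\|A(\ka)u\|=o(|\ka|)$ along a sequence $\ka\to0$. Their components orthogonal to $\ker A_0$ are $O(|\ka|)$. In the limit we obtain $\xi\ne0$, $0\neq u_0\in\ker A_0$ and $u_1$ with
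\[
A_0u_1+A_1(\xi)u_0=0.
\]
Then $i(\xi\cdot z)u_0+u_1$ is an unbounded solution of $Au=0$, which contradicts Lemma \ref{L:graph}.

\subsection{From the graph to a potential}

Surround the vertices $z$ by small balls $O_z$ with disjoint closures. For each edge $e=zz'$, choose a thin ellipsoid along $e$ that overlaps $O_z$ and $O_{z'}$. We require that the closures of the ellipsoids be disjoint and meet no other closed balls. Let $\rho_z$ and $\rho_e$ be affine images of the bump function $\exp(-1/(1-|x|^2))$ that are positive exactly on these balls and ellipsoids, normalized so that $\int\rho_z=1$. We make all choices $G$-invariantly. Put
\[
\rho_0=\sum_z\rho_z,\qquad\rho_1=\sum_ec_e\rho_e,\qquad\rho=\rho_0+\epsilon(\rho_1+\delta),\qquad 0<\epsilon,\delta<1.
\]
Let $W$ be a smooth invariant function that equals a constant $W_z$ on $O_z$. The numbers $c_e>0$ and $W_z$ will be chosen below. The operator $-\rho^{-1}\nabla\cdot\rho\nabla+\epsilon W$ is conjugate, by multiplication by $\sqrt\rho$, to $-\Delta+V$ with the smooth invariant potential
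\[
V=\rho^{-1/2}\Delta\rho^{1/2}+\epsilon W.
\]

Its eigenvalue problem at the energy $\epsilon\lam$, $|\lam|\le1$, has the quadratic form
\begin{equation}\label{E:form}
Q(u)+\int(W-\lam)\rho|u|^2,\qquad Q(u)=\int\big(\epsilon^{-1}\rho_0+\rho_1+\delta\big)|\nabla u|^2 .
\end{equation}
Here $u$ has some quasimomentum $k'$, and periodic quantities are integrated or summed over one cell.

The weights $\rho_z$ and $\rho_e$ are log-concave, so each of them satisfies the Poincar\'e inequality \cite{Bobkov}. So does the constant weight on a large ball. Each $\rho_e$ overlaps some $\rho_z$. Therefore, if all the averages $u_z=\int\rho_zu$ vanish, then
\begin{equation}\label{E:poincare}
\int(\rho_1+\delta)|u|^2\le CQ(u),\qquad\int\rho|u|^2\le C\epsilon\,Q(u),
\end{equation}
with $C$ independent of $\epsilon$, $\delta$ and $k'$. Thus, for small $\epsilon$, the form \eqref{E:form} is coercive on this subspace. Its minimum over the functions with prescribed averages $(u_z)$ is then its Schur complement. This is a finite Hermitian matrix $\mathfrak m(k',\lam)$, which is equivariant, and whose kernel is equivariantly isomorphic to the eigenspace at the energy $\epsilon\lam$.

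Let $\epsilon\to0$ with $\delta$ fixed. The minimizers are bounded in $H^1$, and their weak limits equal $u_z$ on $O_z$. By lower semicontinuity, and by using such functions as competitors, we see that the minimum tends to
\[
\min\Big\{\int(\rho_1+\delta)|\nabla u|^2:\ u=u_z\text{ on }O_z\Big\}+\sum_z(W_z-\lam)|u_z|^2 .
\]
Now let $\delta\to0$. The first term decreases to the corresponding infimum with $\delta=0$. Since the ellipsoids are disjoint, this infimum is $\sum_ec_e\sigma_e|u_z-u_{z'}|^2$. The constants $\sigma_e$ do not depend on the $c_e$, and they are positive by the Poincar\'e inequality. Choose $c_e$ so that $c_e\sigma_e$ are the coefficients of $A$, and then choose $W_z$ to adjust the diagonal. With this choice the iterated limit of $\mathfrak m(k',\lam)$ is $h(k')-\lam$.

The convergence holds with all derivatives in $(k',\lam)$. Indeed, choose a smooth map $X$ of $\R^d$ such that $X(x)-x$ is periodic and $X=z$ on $O_z$. We pass from $k'$ to $k'+\ka$ by multiplying by $e^{i\ka\cdot X}$. This multiplies $u_z$ by $e^{i\ka\cdot z}$ and turns \eqref{E:form} into a polynomial in $\ka$. The new terms involve only the weight $\rho_1+\delta$, because $\nabla X=0$ on $\supp\rho_0$. Hence, by \eqref{E:poincare}, the Schur complement is holomorphic and bounded in a complex neighborhood of $(k',\lam)$, uniformly in $\epsilon$ and $\delta$. Vitali's theorem gives the claim.

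Choose $\delta$, and then $\epsilon$, sufficiently small. Away from the orbit of $k$, the matrix $\mathfrak m$ is invertible for small $\lam$. Near $k$, take a further Schur complement onto $\cE=\ker h(k)$. For $h-\lam$ the resulting family satisfies the hypotheses of Lemma \ref{L:stable}, by the previous subsection. For $\mathfrak m$ it is equivariant and $C^3$-close to that family. As in the proof of Theorem \ref{T:main}, it follows that $\epsilon\lam'$ is an edge of $-\Delta+V$ which has type $\cE$ and satisfies Assumption S. The same proof shows that this remains true for all nearby invariant potentials. \qed

\section{Asymptotics of the Green's function}\label{S:green}

We now prove Theorem \ref{T:green}. We follow the scheme of \cite{KR}, with a matrix in place of the band function.

\subsection{The contribution of the edge}

Let $\Phi_j(\ka,x)$ and $\sH_j(\ka)$ be the orthonormal frame at $k_j$ and the matrix introduced after Lemma \ref{L:expand}, with $\Phi_j(0,x)=\Psi_j(x)$. By that lemma and S4,
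\[
\sH_j(\ka)=H_j(\ka)+O(|\ka|^3),\qquad \sH_j(\ka)\ge c|\ka|^2 .
\]
Let $\eta$ be a smooth real cut-off function with small support that equals $1$ near $\ka=0$. Let $K$ be the periodic operator whose fiber at $k_j+\ka$ is $\eta(\ka)$ times the spectral projector onto the small eigenvalues, and whose other fibers vanish. The kernel of $(L+\epsilon)^{-1}K$ is
\[
\sum_j(2\pi)^{-d}\int e^{i\ka\cdot(x-y)}\eta(\ka)\,\Phi_j(\ka,x)\big(\sH_j(\ka)+\epsilon\big)^{-1}\Phi_j(\ka,y)^*\,d\ka .
\]
Since $d\ge3$, it converges uniformly as $\epsilon\downarrow0$. The difference
\[
\sigma_j=\eta\,\big[\Phi_j(\ka,x)\sH_j(\ka)^{-1}\Phi_j(\ka,y)^*-\Psi_j(x)H_j(\ka)^{-1}\Psi_j(y)^*\big]
\]
satisfies $|\p_\ka^\alpha\sigma_j|\le C_\alpha|\ka|^{-1-|\alpha|}$, uniformly in $x$ and $y$. We decompose it dyadically and integrate by parts. The piece with $|\ka|\sim2^{-l}$ contributes at most
\[
C\,2^{-l(d-1)}\big(1+2^{-l}|x-y|\big)^{-d}.
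\]
The sum over $l$ is $O(|x-y|^{1-d})$. The function $(1-\eta)H_j^{-1}$ is a smooth symbol, so its inverse Fourier transform decays rapidly at infinity. Thus the limiting kernel has the asymptotics \eqref{E:green}.

\subsection{The remaining part of the resolvent}

The fibers of $R_\epsilon=(L+\epsilon)^{-1}(I-K)$, regarded as operators on $L^2$ of a cell, are smooth in $(k,\epsilon)$ up to $\epsilon=0$. So $R_\epsilon\to R_0$ in norm. The block of $R_0$ between two cells is a Fourier coefficient of a smooth operator function on $\T^*$. Its norm therefore decays faster than any power of the distance between the cells.

We have $LR_0=R_0L=I-K$, and the kernel of $K$ is smooth and decays rapidly together with its derivatives. Hence, off the diagonal, the kernel of $R_0$ solves an elliptic system in $(x,y)$ with a rapidly decaying right hand side. Interior estimates show that it is $O(|x-y|^{-l})$ for every $l$. This proves Theorem \ref{T:green}. \qed

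\section{Final remarks}\label{S:remarks}
\begin{itemize}
\item A continuous bilinear form of infinite rank has infinite rank on every dense subspace. So Theorems \ref{T:main} and \ref{T:bands} hold in any separable Fr\'echet space that is continuously and densely embedded in $\cX$, for example in spaces of real analytic potentials. We do not treat the space $L^\infty$ used in \cite{TY}.

\item The ball $O$ in Section \ref{S:second} can be placed in any given open set, if $\chi$ is supported elsewhere. Thus the generic behavior is reached by perturbations supported in an arbitrarily small invariant open set.

\item The second part of Theorem \ref{T:bands} shows that the critical points of simple band functions are generically non-degenerate in every symmetry class. It also shows that $M_1\ne0$ wherever symmetry allows a non-scalar linear term. For a generic honeycomb potential, therefore, every symmetry-induced doublet at a vertex of the Brillouin zone is a Dirac point. For the lowest doublet, Dirac points were established by Fefferman and Weinstein \cite{FW}.

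\item Under Assumption S, the integrated density of states grows like $(E-\lam)^{d/2}$ at the edge. This is the non-degeneracy hypothesis in Klopp's theorem on internal Lifshitz tails \cite{Klopp}. It therefore holds for a generic periodic background with any prescribed space group.

\item In the magnetic and spin--orbit cases, the first order coefficients are a part of the generic data. We do not claim that varying the scalar potential alone suffices there. Also, Theorem \ref{T:converse} is proved only in the Schr\"odinger case.
\end{itemize}

\end{document}
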